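\documentclass[a4paper]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\N}{\mathbb N}
\newcommand{\A}{\mathcal A}
\newcommand{\E}{\mathbb E}
\newcommand{\sS}{\mathsf S}
\newcommand{\sD}{\mathsf D}
\newcommand{\ch}{\mathfrak c}
\newcommand{\Ql}{Q^{\rm loc}}
\newcommand{\Qf}{Q^{\rm far}}
\newcommand{\ang}[1]{\langle #1\rangle}
\newcommand{\ol}{\overline}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\ad}{\operatorname{ad}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Hearing a drum with the fractional Laplacian]
{Hearing the shape of a generic convex drum with the fractional Laplacian}
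\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $0<a<1$, and consider the restricted Dirichlet realization of
$(-\Delta)^a$ on a smooth, strictly convex domain $\Omega\subset\R^2$.
We reduce its eigenvalue problem exactly to the Helmholtz equation with a
Robin condition, and determine the nonlocal part of the boundary operator.
This part makes the wave trace singular at times that are not lengths of
closed billiard trajectories. The new singularities carry information on the
Euclidean distances between boundary points.

From this we obtain a positive answer to Kac's question for generic analytic
convex domains: within a residual class of such domains, the eigenvalues of
$(-\Delta)^a$ determine the domain up to congruence. No symmetry, and no
closeness to a disc, is assumed.
\end{abstract}

\maketitle

\section{Introduction}\label{sec1}

For $0<a<1$ and a bounded open set $\Omega\subset\R^2$, the restricted
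Dirichlet problem
\begin{equation}\label{eq:1.1}
((-\Delta)^au)|_\Omega=k^{2a}u|_\Omega,\qquad
u\in H^a(\R^2),\quad \supp u\subset\ol\Omega,
\end{equation}
has nontrivial solutions for a sequence $0<k_1\le k_2\le\dots$, counted with
multiplicity. We ask whether this sequence, for one fixed $a$, determines
$\Omega$.

For $a=1$ this is the question of Kac \cite{K66}. The answer is negative for
polygons (Gordon, Webb and Wolpert \cite{GWW92}). Zelditch \cite{Z09} showed
that the spectrum is injective on a generic class of analytic domains having
a mirror symmetry, and Hezari and Zelditch \cite{HZ22} showed that ellipses of
small eccentricity are determined by their spectra. To our knowledge, the case
of generic analytic domains without symmetry is open, also for convex ones.

Less has been known for $a<1$. The spectrum gives the area (Blumenthal and
Getoor \cite{BG59}) and the perimeter (Ba\~nuelos and Kulczycki \cite{BK08},
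Frank and Geisinger \cite{FG16}), so that discs can be recognized. Ivrii
\cite{I16} studied the reflection of singularities in order to obtain a
two-term Weyl law; see also the recent account in Zhang \cite{Zh26},
Sect.\ 1.5. Inverse problems with a Dirichlet-to-Neumann operator as data are
treated by Gimperlein and Goffeng \cite{GG26}. Here the only data are the
eigenvalues.

\medskip
A related result is Grubb's exact Green's formula \cite{G20}. She writes a
fractional power as a Cauchy integral of resolvents, passes to normal
coordinates, and uses plus- and minus-factors in the normal variable to find
the operator in the boundary term. For $(-\Delta)^a$ the outcome is a local
boundary form of the same shape as that of $-\Delta$. We carry out a boundary
reduction for $(-\Delta)^a-k^{2a}$, uniformly for large $k$. It turns
\eqref{eq:1.1} into
\begin{equation}\label{eq:1.2}
(-\Delta-k^2)v=0\text{ in }\Omega,\qquad
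k^{-1}\partial_\nu v=Q(k)v\text{ on }\partial\Omega
\end{equation}
(Theorem \ref{T3.2}). The boundary operator is now nonlocal: away from the
diagonal its kernel is asymptotic to a negative multiple of
\begin{equation}\label{eq:1.3}
k^{-1-2a}K(x,y),\qquad K(x,y)=|x-y|^{-2-2a}
\end{equation}
(Theorem \ref{T4.4}). Thus a wave that meets the boundary perpendicularly
sends out a weak perpendicular wave from every other boundary point.

Call a billiard trajectory a \emph{normal chord} when it is perpendicular to
$\partial\Omega$ at both ends and at none of its reflections. Let
$\ch_1,\ch_2$ be normal chords with lengths $L_1,L_2$ and pairs of endpoints
$u_i=(x_i,y_i)$. Under nondegeneracy conditions we show that
$\sum_je^{-itk_j}$ is singular at $L_1$, $L_2$ and $L_1+L_2$, and that these
three singularities determine the number
\begin{equation}\label{eq:1.4}
\mathcal I(u_1,u_2)=
\frac{K(x_1,x_2)K(y_1,y_2)+K(x_1,y_2)K(y_1,x_2)}{K(x_1,y_1)K(x_2,y_2)}
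\end{equation}
(Theorem \ref{T5.3}). Nothing of this kind occurs for $a=1$. The numbers
\eqref{eq:1.4} lead to the main result (Theorem \ref{T6.6}):

\smallskip
\emph{Let $0<a<1$. Two generic convex domains with analytic boundaries of
positive curvature are congruent if they have the same eigenvalues in
\eqref{eq:1.1}.}
\smallskip

Genericity is a condition on each domain separately, and it holds on a
residual set of analytic support functions (Lemma \ref{L6.2}). As in
\cite{Z09}, both domains are required to lie in the class; a nongeneric
isospectral partner is not excluded.

Several of the tools are known. The splitting of the resolvent in Section 3 is
a form of Kato's formula \cite{Ka60}. The half-line factorization in Section 4
is the one behind Kwa\'snicki's generalized eigenfunctions \cite{Kw11}. The
multiple reflection expansion comes from Balian and Bloch \cite{BB72}, see also
\cite{HZ04,Z09}, and the use of multijet transversality for billiards comes
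from Petkov and Stoyanov \cite{PS17}.

\medskip
\noindent\emph{Plan of the paper:} Section 2 fixes the notation. Section 3
gives the reduction to \eqref{eq:1.2}, and Section 4 the structure of $Q$. The
singularities of the wave trace are found in Section 5, and the domain is
recovered from them in Section 6. The Appendix shows that rays close to the
boundary do not disturb the calculation.

\section{Notation and preliminaries, billiards and local operators}\label{sec2}

Throughout, $\Omega$ is bounded and convex, with $C^\infty$ boundary of
curvature $\kappa>0$ and length $\ell$. We write
$\Omega_-=\R^2\setminus\ol\Omega$. The boundary is parametrized by arclength as
$x(s)$, $s\in\T=\R/\ell\mathbb Z$. The interior normal is $\nu$, and $\gamma_0$
is restriction to the boundary. By $d$ we denote a smooth function that equals
the signed distance near $\partial\Omega$ (positive inside), has no other
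zeros, and is constant near infinity.

A point $(s,\xi)$ with $|\xi|<1$ represents the unit speed billiard trajectory
with tangential velocity $\xi$ at $x(s)$. With $r=|x(s)-x(s')|$, one flight
leads from $(s',-\partial_{s'}r)$ to $(s,\partial_sr)$, and
$\partial_s\partial_{s'}r\ne0$ for $s\ne s'$. Let $\mathcal L$ consist of the
lengths of all periodic trajectories and the numbers $\ell,2\ell,\dots$. We use
three classical facts \cite{AM77,GM79,PS17}:
\begin{itemize}
\item the length of $N$ flights tends to infinity with $N$, uniformly for
initial points in a compact subset of $\{|\xi|<1\}$;
\item $\mathcal L$ is closed;
\item the wave trace of the Neumann Laplacian on $\Omega$ is smooth on
$\R_+\setminus\mathcal L$ (the Poisson relation).
\end{itemize}

Trajectories are identified with their reverses. A normal chord is determined
by either endpoint, so different normal chords have no common endpoint. Its two
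endpoints are different, since otherwise it would equal its reverse and have a
perpendicular reflection in the middle. Any trajectory that is perpendicular at
both ends runs back and forth along one normal chord. We let $\mathcal S$ be
the set of nonempty finite sums of lengths of normal chords, with repetitions
allowed. It is closed, by the first fact above.

The small parameter is $h$. Operators depend holomorphically on $k$, and we put
$z=hk$. We use the semiclassical calculus \cite{Zw12}; the symbols of $\psi$do's
may depend on $h$ and $k$ within bounded subsets of the symbol classes. The
space $H^s$ has the norm $\|u\|_s=\|\ang{hD}^su\|$, and $\dot H^s$, $\ol H^s$
are the supported and restricted spaces, as in \cite{G20}. The ordinary Sobolev
norms on $\T$ are written $|f|_s$. Pairings $\ang{\cdot,\cdot}$ are bilinear.
The map $\gamma_0\colon\ol H^1\to H^{1/2}(\T)$ has norm $O(h^{-1/2})$, and has a
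right inverse of norm $O(h^{1/2})$ with values supported in $|d|\le h$. Norms of
operators on $\T$ are taken between the spaces $H^{\pm1/2}$, according to their
orders.

Let
\[
D_h=\{|k-h^{-1}|\le2h^{-1/4}\},\qquad
\Gamma=\{k:\Im k=1,\ |\Re k-h^{-1}|\le h^{-1/4}\},
\]
with $\Gamma$ oriented to the right. A family is \emph{negligible} if, for each
$M$, it is $O(h^\infty)$ on the part of $D_h$ where $|\Im k|\le M\log(1/h)$. A
\emph{cutoff} is an operator $b=\chi(s)\beta(hD_s)$, with $\chi,\beta$ smooth and
$\beta$ constant near $\pm\infty$; its support is $\supp\chi\times\supp\beta$. A
holomorphic family $A$ on $D_h$ of norm $O(h^{-C})$ is \emph{local} if $b'Ab$ is
negligible for all cutoffs with disjoint supports. It suffices to test this
separately with functions of $s$ and of $hD_s$. Products of local families are
local, and so are $\psi$do's. Finally, a holomorphic family $A$ has
\emph{delay in} the closed interval $J$ if
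\[
\|A(k)\|\le h^{-C}\sup_{t\in J}|e^{ikt}|\quad\text{on }D_h.
\]

\begin{lem}\label{L2.1}
$1^\circ$ If $\ad_{\partial_s}^jA=O(h^{-C-j/2})$ for all $j$, then
$\beta'(hD_s)A\beta(hD_s)=O(h^\infty)$ for cutoffs with disjoint supports.

$2^\circ$ Let $A$ be local. Suppose that $A^{-1}$ and all
$\ad_{\partial_s}^jA$ are $O(1)$, and that $[A,\chi]=O(h^a)$ for
$\chi\in C^\infty(\T)$. Then $A^{-1}$ is local, and it maps bounded subsets of
$C^\infty(\T)$ into bounded subsets.

$3^\circ$ Let $\varphi\in C_0^\infty(I)$, $I$ a bounded interval, and let $A$
have delay in $J$ with $J\cap\ol I=\emptyset$. Then
$\int_\Gamma\hat\varphi(k-h^{-1})A(k)\,dk=O(h^\infty)$. When $J$ lies to the
right of $I$, the hypothesis is needed only for $\Im k\ge1$.
\end{lem}

\begin{proof}
$1^\circ$ Commute repeatedly with a function $\beta_1(hD_s)$ that separates the
supports, using $\|[\beta_1(hD_s),A]\|\le Ch\|[\partial_s,A]\|$.

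$2^\circ$ All $\ad^j_{\partial_s}A^{-1}$ are bounded. This gives the last
assertion, and locality in frequency by $1^\circ$. If $\chi'=1$ near
$\supp\chi$, $\chi g=0$ and $f=A^{-1}g$, then
$\chi f=A^{-1}[A,\chi]\chi'f+O(h^\infty)$. A nested sequence of such functions
gains $h^a$ at each step.

$3^\circ$ Move $\Gamma$ to $\Im k=\pm M\log(1/h)$, and use
$|\hat\varphi(k)|\le C_N\ang k^{-N}\sup_{t\in I}|e^{-ikt}|$.
\end{proof}

\section{Reduction to the Laplacian}\label{sec3}

The function $a/(\zeta^a-1)$ on $\mathbb C\setminus\,]-\infty,0]$ has just one
pole, at $\zeta=1$, with residue $1$. Cauchy's formula, with the contour
collapsed onto the cut, gives
\begin{equation}\label{eq:3.1}
\omega(\xi)\equiv\frac a{|\xi|^{2a}-1}-\frac1{|\xi|^2-1}
=\frac{a\sin\pi a}\pi\int_0^\infty
\frac{t^a}{|t^ae^{i\pi a}-1|^2}\,\frac{dt}{t+|\xi|^2}.
\end{equation}
Hence $\omega$ is positive and decreasing in $|\xi|$, with $\omega(0)=1-a$.
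Outside $\xi=0$ it is an elliptic symbol of order $-2a$. Near $0$ it is a
smooth function minus $a\sum_{j\ge1}|\xi|^{2aj}$. We also note that
\begin{equation}\label{eq:3.2}
(|\xi|^2-1)\omega+1=\frac1m,\qquad
m(\xi)=\frac{|\xi|^{2a}-1}{a(|\xi|^2-1)}\asymp\ang\xi^{2a-2}.
\end{equation}

Let $R=\omega(D/k)$. Replacing $|\xi|$ by $|\xi|/z$, we define it for $z$ in a
small fixed disc around $1$. By the description of $\omega$, $R=R'+R''$, where
$R'$ is a $\psi$do of order $-2a$ with kernel supported in $|x-y|\le2h$, and
$R''$ has a convolution kernel satisfying
\begin{equation}\label{eq:3.3}
|\partial^\alpha R''(x)|\le C_\alpha h^{2a}(h+|x|)^{-2-2a-|\alpha|}.
\end{equation}
Moreover, with a constant $c_a>0$,
\begin{equation}\label{eq:3.4}
h^{-2a}R(x)\to c_a|x|^{-2-2a}\ \text{ in }C^\infty(\R^2\setminus\{0\})
\quad\text{as }h\to0,\ z\to1.
\end{equation}

On $\mathcal H=\ol H^1(\Omega_-)\times\dot H^{-a}(\ol\Omega_-)$, with elements
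$U=(v,\psi)$, consider the symmetric form
\begin{equation}\label{eq:3.5}
\E(U,U')=\int_{\Omega_-}(k^{-2}\nabla v\cdot\nabla v'-vv')\,dx
+\ang{\psi,v'}+\ang{\psi',v}-\ang{R\psi,\psi'}.
\end{equation}
Let $\mathcal H_0$ be the subspace where $\gamma_0v=0$.

\begin{lem}\label{L3.1}
For $z$ in a small fixed disc around $1$, the form $\E$ is uniformly invertible
on $\mathcal H_0$. For $f\in H^{1/2}(\T)$ there is thus a unique
$U_f=(v_f,\psi_f)$ with $\gamma_0v_f=f$ and $\E(U_f,\mathcal H_0)=0$. The formula
\begin{equation}\label{eq:3.6}
\E(U_f,U')=k^{-1}\ang{Q(k)f,\gamma_0v'},\qquad U'\in\mathcal H,
\end{equation}
defines a bounded holomorphic family $Q\colon H^{1/2}\to H^{-1/2}$, equal to its
transpose. For real $k$, $Q$ is real, $\ang{Qf,\bar f}\ge c\|f\|^2_{1/2}$, and
$k^{-1}Q(k)$ is nonincreasing in $k$.
\end{lem}

\begin{proof}
Let $k$ be real. Then $R$ is coercive on $\dot H^{-a}$, so $\psi$ can be
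eliminated. What remains is the form
\[
\|k^{-1}\nabla v\|^2-\|v\|^2+
\sup_\psi\bigl(2\Re\ang{\psi,\bar v}-\ang{R\psi,\bar\psi}\bigr).
\]
Choosing $\psi=v/(1-a)$ and using $\omega\le1-a$, we see that it is at least
$\|k^{-1}\nabla v\|^2+\frac a{1-a}\|v\|^2$. It is nonincreasing in $k$, because
$R$ increases with $k$. Its minimum subject to $\gamma_0v=f$ is
$k^{-1}\ang{Qf,\bar f}$. This proves the statements for real $k$. The extension
to complex $z$ follows by a Neumann series.
\end{proof}

For real $k$, a function $u\in\dot H^a(\ol\Omega)$ solves \eqref{eq:1.1}
precisely when
\[
\psi=a^{-1}(1-|D/k|^{2a})u
\]
lies in $\dot H^{-a}(\ol\Omega_-)$. By \eqref{eq:3.2}, $v=u+R\psi$ then satisfies
\begin{equation}\label{eq:3.7}
(-k^{-2}\Delta-1)v+\psi=0\text{ in }\R^2,\qquad v=R\psi\text{ in }\Omega_-,
\end{equation}
so that $v\in H^{2-a}\subset H^1$. Conversely, if
$(v,\psi)\in H^1\times\dot H^{-a}(\ol\Omega_-)$ satisfies \eqref{eq:3.7}, then
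$u=v-R\psi$ is in $\dot H^a(\ol\Omega)$, and \eqref{eq:3.2} gives back the formula
for $\psi$. We now split the weak form of \eqref{eq:3.7} into its parts over
$\Omega$ and $\Omega_-$. The second part is turned into a boundary term by the
Green's formula \eqref{eq:3.6}. We have obtained:

\begin{thm}\label{T3.2}
For real $k$, the space of solutions of \eqref{eq:1.1} is isomorphic to the
nullspace in $\ol H^1(\Omega)$ of the form
\begin{equation}\label{eq:3.8}
\A(k)(v,v')=\int_\Omega(k^{-2}\nabla v\cdot\nabla v'-vv')\,dx
+k^{-1}\ang{Q(k)\gamma_0v,\gamma_0v'},
\end{equation}
that is, to the space of solutions of \eqref{eq:1.2}.
\end{thm}

\section{The boundary operator $Q$}\label{sec4}

The estimates in this section are uniform for $z$ in a fixed disc around $1$.
Limits refer to $h\to0$, $z\to1$.

Let $Y$ be the rotated gradient of a function of $d$ supported in a collar of
$\partial\Omega$, chosen so that $Y=\partial_s$ on the boundary. Let $T_t$ be the
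pullback by its flow. The flow preserves area and $d$, and it is the translation
on $\T$. For $\chi\in C_0^\infty(\R^2)$, the bound \eqref{eq:3.3} and Schur's test
give
\begin{equation}\label{eq:4.1}
|\E(\chi U,U')-\E(U,\chi U')|\le Ch^a\|U\|\,\|U'\|.
\end{equation}

\begin{lem}\label{L4.1}
All $\ad_{\partial_s}^jQ$ are $O(1)$, and $[Q,\chi]=O(h^a)$ for
$\chi\in C^\infty(\T)$. For $\frac12<\sigma<\min\{1,\frac12+2a\}$, for all $N$,
and for $\phi$ supported in a fixed compact set,
\begin{align}
\|\ang{d/h}^\sigma U_f\|&\le Ch^{1/2}\|f\|_{1/2},\label{eq:4.2}\\
|\ang{\psi_f,\phi}|&\le C_Nh\,|f|_{-N}\|\phi\|_{C^{N+2}}.\label{eq:4.3}
\end{align}
\end{lem}

\begin{proof}
The bound on $[Q,\chi]$ follows from \eqref{eq:3.6} and \eqref{eq:4.1}.

Put $\delta=h/\varepsilon$ and $w=\ang{d/\delta}^\sigma$. We claim that
$\E(w^{-1}U,wU')$ differs from $\E(U,U')$ by a form of norm $O(\varepsilon^a)$.
Since $|(h\partial)^\alpha w|\le C_\alpha\varepsilon w$ for $\alpha\ne0$, only
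$R''$ needs attention. We have
\[
\Bigl|\frac{w(x)}{w(y)}-1\Bigr|\le C\Bigl(\frac{|x-y|}\delta\Bigr)^a
+\frac C{w(y)}\Bigl(\frac{|x-y|}\delta\Bigr)^\sigma1_{\{|x-y|>\delta\}},
\]
where the second term is needed only for $y$ in the collar. The first term
contributes $O(\varepsilon^a)$ by Schur's test. For the second, note that the
kernel $1_{\{|x-y|\le\lambda\}}$ maps $L_2$ of a parallel curve into $L_2(\R^2)$
with norm $O(\lambda^{3/2})$. Summing over dyadic $\lambda\ge\delta$ we get the
norm $O(h^{2a}\delta^{-1/2-2a})$ for each curve. Integration in $d$ against $1/w$
costs a factor $\delta^{1/2}$, so the total is $O(\varepsilon^{2a})$. The same
argument applies with $h\partial$ on either side. This proves the claim. For a
fixed small $\varepsilon$ the form $\E$ is thus also invertible in the weighted
norms, and \eqref{eq:4.2} follows.

The commutators $\ad_Y^jR$ have the same structure as $R$: a $\psi$do of order
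$-2a$ with kernel in $|x-y|\le2h$, plus a kernel whose derivatives
$(h\partial)^\alpha$ are $O(h^{2a}(h+|x-y|)^{-2-2a})$. So
$\E(T_t\,\cdot,T_t\,\cdot)$ is smooth in $t$, uniformly in $h$, also in the
weighted norms. The same then holds for $T_{-t}QT_t$ and for
$h^{-1/2}P_t=h^{-1/2}T_{-t}PT_t$, where $Pf=\psi_f$. This bounds
$\ad^j_{\partial_s}Q$. It also gives
$P\partial_s^j=\sum_i\binom jiY^iP^{(j-i)}$, where the
$P^{(i)}=\partial_t^iP_t|_{t=0}$ satisfy the bound \eqref{eq:4.2}. Finally
$\|\phi/w\|_1\le Ch^{1/2}\|\phi\|_{C^1}$, and \eqref{eq:4.3} follows on writing
$f=(1+\partial_s)^{N+1}f_0$.
\end{proof}

\begin{lem}\label{L4.2}
For $\beta\in C_0^\infty(\R\setminus\{0\})$, the operator $Q\beta(hD_s)$ is a
$\psi$do. Its symbol is $q\beta+O(h)$, where $q(s,\xi)$ is real and even in $\xi$
when $k$ is real.
\end{lem}

\begin{proof}
Modify $\omega$ in a small ball $|\xi|\le\varepsilon$ so that it becomes smooth.
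The change is small in the supremum norm, so the construction of Lemma
\ref{L3.1} still applies and gives $R^\sharp$, $\E^\sharp$, $Q^\sharp$. As
$R^\sharp$ is a $\psi$do, conjugation of $\E^\sharp$ by $T_t$ and by factors
$e^{it'\phi/h}$, with $\phi\in C_0^\infty$ real, gives forms that are smooth in
the parameters, uniformly in $h$. The same then holds for $Q^\sharp$. By Beals's
theorem \cite{Zw12}, $Q^\sharp\beta(hD_s)$ is a $\psi$do.

Next, $\ang{(Q-Q^\sharp)f,g}=-k\ang{(R-R^\sharp)\psi_f,\psi_g^\sharp}$. The norm of
$T_t$ grows at most polynomially in $t$, so Taylor expansion of $P_t$ gives
\[
P\beta(hD_s)=\frac1{2\pi}\int\hat\beta(t)T_{ht}P_{ht}\,dt
\sim\sum_j\frac{(-ih)^j}{j!}\beta^{(j)}(-ihY)P^{(j)}.
\]
The $\psi$do's $\beta^{(j)}(-ihY)$ are microsupported where
$Y\cdot\xi\in\supp\beta$. For small $\varepsilon$ this is disjoint from
$|\xi|\le2\varepsilon$, and hence $(Q-Q^\sharp)\beta(hD_s)=O(h^\infty)$. The last
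assertion holds because $Q$ is real and symmetric.
\end{proof}

\begin{lem}\label{L4.3}
There are real constants $q_0>0$ and $c_1\ne0$ such that, for
$f\in C^\infty(\T)$, $Qf\to q_0f$ in $C^\infty(\T)$ and
$h^{-1}\psi_f\to c_1f\,ds$ in $\mathcal D'(\R^2)$.
\end{lem}

\begin{proof}
Let $\E^0$ be the form \eqref{eq:3.5} with $k=1$ on the half-line $y>0$. The
proof of Lemma \ref{L3.1} gives a unique solution $U^0=(v_0,\psi_0)$, necessarily
real, of
\begin{equation}\label{eq:4.4}
-v''-v+\psi=0,\quad v=\omega(D_y)\psi\quad\text{for }y>0,
\end{equation}
with $v_0(0)=1$. Put $q_0=\E^0(U^0,U^0)>0$.

We can find $\psi_0$ by factorization. The function $\log(m\ang\xi^{2-2a})$ is
bounded and locally H\"older continuous on $\R$. Therefore $m=m_+\ol{m_+}$, where
$m_+$ is continuous on $\R$ and holomorphic in the lower half-plane, with
$|m_+|\asymp\ang\xi^{a-1}$ there. Then $\psi=\mathcal F^{-1}m_+$ lies in
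$\dot H^{-a}(\ol\R_+)$. By \eqref{eq:3.2},
\[
((D_y^2-1)\omega(D_y)+1)\psi=\mathcal F^{-1}(1/\ol{m_+}),
\]
which is supported in $y\le0$. So $\psi$ gives a nonzero solution of
\eqref{eq:4.4}, with $v\in\ol H^{2-a}$ by the differential equation. By
uniqueness, $\hat\psi_0$ is a nonzero multiple of $m_+$. In particular it is
continuous, and $c_1=\hat\psi_0(0)\neq0$.

Approximate $U^0$ within $\varepsilon$ by a smooth compactly supported pair $U^1$
with $v_1(0)=1$ and $\psi_1\in C_0^\infty(\R_+)$. Set $y=-d/h$ and
$\tilde U=f(s)U^1(y)$. Then for $U'\in\mathcal H$,
\[
\E(\tilde U,U')=h\,\E^0\Bigl(U^1,\int f(s)(\eta U')(s,\cdot)\,ds\Bigr)
+o(h^{1/2})\|U'\|,
\]
where $\eta$ cuts off to the collar. Indeed, when $\mathcal F^{-1}\omega$ is cut
off to a bounded set, this follows by passing to the coordinates $(s,y)$, and the
cut-off symbols approximate $\omega$ in the norm $\sup\ang\xi^{2a}|\cdot|$. It
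follows that $\|U_f-\tilde U\|\le(C\varepsilon+o(1))h^{1/2}$. Hence
$\ang{Qf,g}\to q_0\ang{f,g}$, and the convergence holds in $C^\infty$ by Lemma
\ref{L4.1}.

Let $\chi\in C_0^\infty(\R)$ equal $1$ near $0$. By the same approximation,
\[
h^{-1}\ang{\psi_f,\chi(y/L)\phi}\to
\ang{\psi_0,\chi(\cdot/L)}\int f\phi\,ds .
\]
By \eqref{eq:4.2}, omitting $\chi(y/L)$ changes the left-hand side by
$O(L^{1/2-\sigma})+o(1)$. It remains to let $L\to\infty$.
\end{proof}

We can now isolate the nonlocal part of $Q$.

\begin{thm}\label{T4.4}
One can write $Q=\Ql+\Qf$, where both terms are holomorphic, symmetric, and real
for real $k$, and:

$1^\circ$ $\Ql$ is local.

$2^\circ$ $\Qf=\Pi\Qf\Pi$, where $\Pi$ is the projection onto
$|D_s|\le h^{-1/2}$. Each $C^j$-norm of the kernel of $\Qf$ is
$O(h^{1+2a}\log(1/h))$.

$3^\circ$ With $c_0=c_ac_1^2>0$,
\[
h^{-1-2a}\Qf(s,s')\to-c_0K(x(s),x(s'))\quad\text{in }C^\infty(\{s\ne s'\}).
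\]
\end{thm}

\begin{proof}
Let $f$ be supported in a closed arc $J_1$. Let $\chi,\chi'\in C_0^\infty(\R^2)$
equal $1$ near $x(J_1)$, with $\chi=1$ near $\supp\chi'$. Then
$(1-\chi)U_f\in\mathcal H_0$, and for $U'\in\mathcal H_0$,
\[
\E((1-\chi)U_f,U')=\E(U_f,\chi U')-\E(\chi U_f,U').
\]
Insert $U_f=(1-\chi')U_f+\chi'U_f$ on the right. The first part is estimated by
\eqref{eq:4.1}. The second gives $\ang{(1-\chi)R\chi'\psi_f,\psi'}$, which is
estimated by \eqref{eq:3.3} and \eqref{eq:4.3}. So
\[
\|(1-\chi)U_f\|\le Ch^a\|(1-\chi')U_f\|+C_Nh^{1+2a}|f|_{-N}.
\]
By iteration, the first term on the right can be replaced by
$C_Nh^{N+1}\|f\|_{1/2}$.

Let $g$ be supported in a disjoint arc $J_2$, and choose such functions
$\chi_1,\chi_2$ for the two arcs, with disjoint supports. Since $U_f$ and $U_g$
are $\E$-orthogonal to $\mathcal H_0$,
\begin{equation}\label{eq:4.5}
k^{-1}\ang{Qf,g}=-\ang{R\chi_1\psi_f,\chi_2\psi_g}
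-\E((1-\chi_1)U_f,(1-\chi_2)U_g).
\end{equation}
Using \eqref{eq:4.3} in both variables, we find for all $N$
\begin{equation}\label{eq:4.6}
|\ang{Qf,g}|\le C_N\bigl(h^{1+2a}|f|_{-N}|g|_{-N}
+h^N\|f\|_{1/2}\|g\|_{1/2}\bigr).
\end{equation}
For fixed smooth $f,g$ the last term in \eqref{eq:4.5} is $O(h^{2+4a})$. Thus
\eqref{eq:3.4} and Lemma \ref{L4.3} give
\begin{equation}\label{eq:4.7}
h^{-1-2a}\ang{Qf,g}\to-c_0\iint K(x(s),x(s'))f(s')g(s)\,ds\,ds'.
\end{equation}

Define $Q_\rho$ by multiplying the kernel of $Q$ by a smooth even function of
$s-s'$ that vanishes near $0$ and equals $1$ for $|s-s'|\ge\rho$. By a partition
of unity and Fourier series, $Q_\rho$ satisfies \eqref{eq:4.6} for all $f,g$, with
constants depending on $\rho$. Hence $Q_\rho-\Pi Q_\rho\Pi=O(h^\infty)$, and the
kernel of $\Pi Q_\rho\Pi$ is $O(h^{1+2a})$ in $C^\infty$. Let $\rho=\rho(h)$ tend to
$0$ so slowly that each of the countably many constants involved is
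$O(\log(1/h))$, and set $\Qf=\Pi Q_{\rho(h)}\Pi$. This gives $1^\circ$ and
$2^\circ$. On a compact set off the diagonal, the kernel agrees with that for a
fixed small $\rho$ up to $O(h^\infty)$. So $3^\circ$ follows from \eqref{eq:4.7}.
\end{proof}

By $2^\circ$, the statements on $Q$ in Lemmas \ref{L4.1}--\ref{L4.3}, and its
positivity, also hold for $\Ql$.

\section{Singularities of the wave trace}\label{sec5}

For $\varphi\in C_0^\infty(\R_+)$ we set
\begin{equation}\label{eq:5.1}
\Theta_\varphi(h)=\sum_j\hat\varphi(k_j-h^{-1})
=\Bigl\langle\sum_je^{-itk_j},\varphi(t)e^{it/h}\Bigr\rangle .
\end{equation}
The wave trace is smooth in an open interval $I$ precisely when
$\Theta_\varphi=O(h^\infty)$ for all $\varphi\in C_0^\infty(I)$.

We connect \eqref{eq:1.2} with the Neumann problem by the path
\[
Q_\tau=\tau\Ql\quad(0\le\tau\le1),\qquad
Q_\tau=\Ql+(\tau-1)\Qf\quad(1\le\tau\le2).
\]
Let $\A_\tau$ be \eqref{eq:3.8} with $Q_\tau$ in place of $Q$, and let
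$G_\tau=k^{-1}\gamma_0\A_\tau^{-1}\gamma_0^*$. Thus $G_\tau g=\gamma_0v$, where $v$
solves the Helmholtz equation with
$Q_\tau\gamma_0v-k^{-1}\partial_\nu v=g$.

\begin{lem}\label{L5.1}
For small $h$ and $k\in D_h\setminus\R$, the norms of $\A_\tau^{-1}$ and $G_\tau$
are at most $C/(h|\Im k|)$. If $\supp\varphi\cap\mathcal L=\emptyset$, then
\begin{equation}\label{eq:5.2}
\Theta_\varphi(h)=\int_0^2\tr E_\tau\,d\tau+O(h^\infty),
\end{equation}
where $E_\tau$ has rank $O(h^{-2})$ and, in operator norm, uniformly in $\tau$,
\begin{equation}\label{eq:5.3}
E_\tau=\frac1{2\pi i}\int_\Gamma\hat\varphi'(k-h^{-1})\,
(\partial_\tau Q_\tau)G_\tau\,dk+O(h^\infty).
\end{equation}
\end{lem}

\begin{proof}
For real $k$, the monotonicity in Lemma \ref{L3.1}, the smallness of $\Qf$ and the
trace inequality give
\begin{align*}
-\partial_k\A_\tau(k)(v,\bar v)&\ge h\|h\nabla v\|^2-o(h)\|v\|_1^2,\\
\|v\|_1^2&\le C\|h\nabla v\|^2+C|\A_\tau(k)(v,\bar v)|.
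\end{align*}
We also have
$\A_\tau(k+iy)=\A_\tau(k)+iy\,\partial_k\A_\tau(k)+O(h^2y^2)$. It follows that
$|\A_\tau(k+iy)(v,\bar v)|\ge ch|y|\,\|v\|_1^2$, which proves the first assertion.

So the poles $k_j(\tau)$ of $\A_\tau^{-1}$ in $D_h$ are real and of first order; we
repeat them according to the dimension of the nullspace. The eigenvalues of the
form $\A_\tau(k)$ cross zero strictly downwards as $k$ increases. By comparison
with the Neumann problem there are $O(h^{-2})$ crossings, and the $k_j(\tau)$ are
Lipschitz in $\tau$. At a pole, the residue of $\A_\tau^{-1}$ is the inverse of the
form $\partial_k\A_\tau$ on the nullspace. First-order perturbation theory then
gives, for $F\in C_0^\infty$ supported in the interior of $D_h\cap\R$ and almost
all $\tau$,
\[
\partial_\tau\sum_jF(k_j(\tau))=\tr E_\tau,\qquad
E_\tau=-\sum_{\text{poles }k}F'(k)\operatorname{Res}_k
\bigl((\partial_\tau Q_\tau)G_\tau\bigr).
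\]
Take $F=\chi\hat\varphi(\cdot-h^{-1})$, where $\chi$ cuts off at distance
$h^{-1/4}$ from $h^{-1}$. The sum $\sum_jF(k_j(\tau))$ is $O(h^\infty)$ at $\tau=0$
by the Poisson relation, and it is $\Theta_\varphi+O(h^\infty)$ at $\tau=2$ by
Theorem \ref{T3.2}. This gives \eqref{eq:5.2}.

Extend $\chi$ as $\chi(\Re k)+i\Im k\,\chi'(\Re k)$ and apply Stokes' formula in
$|\Im k|\le1$. By the first assertion and the decay of $\hat\varphi$, only the two
horizontal integrals remain, up to $O(h^\infty)$. The lower one is $O(h^\infty)$, as
one sees by moving it downwards. This gives \eqref{eq:5.3}.
\end{proof}

We next expand $G=G_\tau$, $0\le\tau\le1$, in multiple reflections. Let $\sS$ and
$\sD$ be the operators on $\T$ with kernels $\frac{ik}2H_0^{(1)}(kr)$ and
$\frac i2\partial_{\nu(s')}H_0^{(1)}(kr)$. Green's formula for $-\Delta-k^2$ gives
\begin{equation}\label{eq:5.4}
(1-\sD+\sS Q_\tau)G=\sS.
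\end{equation}
Write $\sS=\sS_0+\sS_1$ and $\sD=\sD_0+\sD_1$, where the kernels of $\sS_0,\sD_0$
are smoothly cut off to $|s-s'|\le h^{1/2}$. Put $n(\xi)=\sqrt{\xi^2-1}$ for
$|\xi|>1$, and $n(\xi)=-i\sqrt{1-\xi^2}$ for $|\xi|<1$. For a cutoff $b$ whose
support avoids $\xi=\pm1$ we have the following, cf.\ \cite{HZ04}.

(a) $b\sS_0$ and $b\sD_0$ are $\psi$do's of orders $-1$ and $0$, with symbols
tending to $b/n$ and $0$. Indeed, in the variable $t=(s-s')/h$ the kernel of
$\sS_0$ tends to $\frac i2H_0^{(1)}(|t|)$, whose Fourier transform is $1/n$. The
kernel of $\sD_0$ has an extra factor $O(ht)$. The part $|t|\sim2^j$ contributes
$O((2^j\ang\xi)^{-\infty})$ to the symbols and their derivatives, since the phase
has $t$-derivative $\pm1-\xi+o(1)$.

(b) In $b\sS_1$ and $b\sD_1$ the kernels may be cut off to $|s-s'|\ge c>0$, with a
negligible error. This is seen by integration by parts in $s$, each step gaining
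$h^{1/2}$. What remains are oscillatory integral operators with phase $kr$. They
move cutoffs along the billiard map, are negligible on $|\xi|>1$, and are $O(1)$
on $\Gamma$ because $\partial_s\partial_{s'}r\ne0$. To leading order the kernels are
\begin{equation}\label{eq:5.5}
\sS_1\approx e^{i\pi/4}\Bigl(\frac k{2\pi r}\Bigr)^{1/2}e^{ikr},\qquad
\sD_1\approx n(-\partial_{s'}r)\,\sS_1 .
\end{equation}

Given such a $b$ and $T>0$, choose $N$ so that every trajectory with $N$ flights
ending in $\supp b$ is longer than $T+1$. Choose $\beta(\xi)\in[0,1]$ vanishing near
$\pm1$, and equal to $1$ outside a neighborhood of $\pm1$ so small that its closure
is met neither by $\supp b$ nor by these trajectories. Define
\[
\tilde\sS=\beta(hD_s)\sS_0+e^{i\pi/4}(1-\beta(hD_s)),\qquad
\mathcal N=\tilde\sS^{-1}(1-\beta(hD_s)\sD_0),
\]
and $Z=(\mathcal N+Q_\tau)^{-1}$. Here $\mathcal N$ is an elliptic $\psi$do of order
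$1$ with limiting symbol in the closed fourth quadrant. So
$e^{i\pi/4}(\mathcal N+Q_\tau)$ is coercive, and $Z$ is bounded and holomorphic in
all of $D_h$. It is local by Lemmas \ref{L2.1} and \ref{L4.1}. Finally set
\begin{equation}\label{eq:5.6}
\begin{aligned}
\mathcal T&=Z\tilde\sS^{-1}(\sD_1-\sS_1Q_\tau),\qquad G^{(0)}=Z,\\
G^{(j)}&=\mathcal T^{j-1}Z\tilde\sS^{-1}(\sD_1+\sS_1\mathcal N)Z\quad(j\ge1).
\end{aligned}
\end{equation}

\begin{lem}\label{L5.2}
The following holds modulo negligible families.

$1^\circ$ For $\Im k\ge1$, $bG-\sum_{j=0}^NbG^{(j)}$ has delay in $[T,\infty[\,$.

$2^\circ$ Let $b'$ be a cutoff, $1\le j\le N$ and $\varepsilon>0$. Then $bG^{(j)}b'$
is a finite sum of terms, each localized within $\varepsilon$ of a trajectory with
$j$ flights from $\supp b'$ to $\supp b$. If this trajectory has length $L$, the
term has delay in $[L-\varepsilon,L+\varepsilon]$.
\end{lem}

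\begin{proof}
Insert fine partitions of unity in $s$ on both sides of every factor $\sS_1$ and
$\sD_1$. All other factors are local. So by (b) a term is negligible unless some
trajectory passes through all its cutoffs. The bound on the delay comes from the
factors $e^{ikr}$. This proves $2^\circ$.

Since $Z\tilde\sS^{-1}$ is local, \eqref{eq:5.4} gives
$b_1(G-Z)=b_1G^{(1)}+b_1\mathcal T(G-Z)$ for any cutoff $b_1$ with $\beta=1$ near its
support. By the choice of $\beta$ this can be iterated $N$ times. The remainder is
$b\mathcal T^N(G-Z)$. Here $b\mathcal T^N$ has delay in $[T,\infty[$ by the argument
just given, and $G-Z=O(h^{-1})$ for $\Im k\ge1$.
\end{proof}

A normal chord with $N$ flights is a critical point of
$\sum_{i=1}^N|x(s_i)-x(s_{i-1})|$, where all of $s_0,\dots,s_N$ vary. It is
\emph{nondegenerate} if the Hessian is invertible.

\begin{thm}\label{T5.3}
To each nondegenerate normal chord $\ch$ there corresponds a function
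$\alpha_\ch(h)$, with $|\alpha_\ch(h)|\asymp h^{3/2+2a}$, such that the following
holds. Let $t_0\in\R_+\setminus\mathcal L$, and let $\varphi$ be supported in a
sufficiently small interval $I$ around $t_0$.

$1^\circ$ If $t_0\notin\mathcal S$, then $\Theta_\varphi=O(h^\infty)$.

$2^\circ$ Suppose that the only way to write $t_0$ as a sum of lengths of normal
chords is as the length of one nondegenerate chord $\ch$, with endpoints $x,y$. Then
\[
\Theta_\varphi=\alpha_\ch\bigl(2t_0\varphi(t_0)K(x,y)+o(1)\bigr).
\]

$3^\circ$ Suppose that the only such way is as the sum of the lengths of two
different nondegenerate chords $\ch_1,\ch_2$, with endpoints $x_i,y_i$. Then
\[
\Theta_\varphi=\alpha_{\ch_1}\alpha_{\ch_2}\Bigl(2t_0\varphi(t_0)
\bigl[K(x_1,x_2)K(y_1,y_2)+K(x_1,y_2)K(y_1,x_2)\bigr]+o(1)\Bigr).
\]
\end{thm}

\begin{proof}
Take $\ol I\subset\R_+\setminus\mathcal L$.

\emph{The part $0\le\tau\le1$ of \eqref{eq:5.2}.} Write $1=\sum b_i$ with finitely
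many cutoffs, and let $b_i'$ equal $1$ near $\supp b_i$. In view of the rank of
$E_\tau$, its trace is $O(h^\infty)$ if all $b_i'E_\tau b_i$ are $O(h^\infty)$ in norm.
For supports in $|\xi|>1$ this follows from Lemmas \ref{L5.2} and \ref{L2.1}, since
$\Ql Z$ has delay $0$. It follows in the same way for small supports in $|\xi|<1$,
since no trajectory with length near $\ol I$ returns to such a support. For small
supports around the points $(s_0,\pm1)$ it is Lemma \ref{LA.1}. By compactness a
suitable partition exists, so this part is $O(h^\infty)$.

\emph{The part $1\le\tau\le2$.} Let $G=G_1$. On $\Gamma$ the trace norm of $\Qf G$ is
$O(h^{2a}\log(1/h))$, and $G_\tau=G(1+(\tau-1)\Qf G)^{-1}$. Hence
\begin{equation}\label{eq:5.7}
\Theta_\varphi\sim\sum_{p\ge1}\frac{(-1)^{p-1}}p\,\frac1{2\pi i}
\int_\Gamma\hat\varphi'(k-h^{-1})\tr\bigl((\Qf G)^p\bigr)\,dk,
\end{equation}
in the sense that finitely many terms give any prescribed power of $h$ as error.

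As $\Qf=\Pi\Qf\Pi$, each $G$ may be cut off on both sides to an arbitrarily small
neighborhood of $\xi=0$. By Lemma \ref{L5.2} it may then be replaced by
$\sum G^{(j)}$, which is $O(1)$ on $\Gamma$. So the $p$'th term in \eqref{eq:5.7} is
\begin{equation}\label{eq:5.8}
O\bigl((h^{1+2a}\log(1/h))^p\bigr).
\end{equation}
Delays add in products. By Lemmas \ref{L5.2} and \ref{L2.1}, contributions that are
not $O(h^\infty)$ come only from neighborhoods of collections of trajectories, each
perpendicular at both ends, with total length in $\ol I$. This proves $1^\circ$. In
the cases $2^\circ$ and $3^\circ$, compactness and nondegeneracy show that for small
$I$ only the given chords occur, with either orientation.

Let $\ch$ be such a chord, of length $L$, with vertices $(s_i,\xi_i)$, $0\le i\le N$.
Let $f,g$ range over bounded subsets of $C^\infty(\T)$. For the part $G_\ch$ of
$G^{(N)}$ localized near $\ch$ we claim that, uniformly on $\Gamma$,
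\begin{equation}\label{eq:5.9}
\ang{G_\ch f,g}=h^{1/2}e^{ikL}\bigl(A_\ch(h)f(s_0)g(s_N)+o(1)\bigr).
\end{equation}
The outermost factors $Z$ in \eqref{eq:5.6} act on $f$ and, by transposition, on $g$.
By Lemmas \ref{L2.1} and \ref{L4.3} they act as multiplication by $(q_0-i)^{-1}$, up
to $o(1)$ in $C^\infty$. At the other vertices $\xi_i\ne0$. There $\Ql$ and $Z$ are
microlocally $\psi$do's, with principal symbols $q$ and $(n+q)^{-1}$, by Lemma
\ref{L4.2}. They only change the amplitudes of the kernels \eqref{eq:5.5}.
Stationary phase in $s_0,\dots,s_N$ now gives \eqref{eq:5.9}, with
\[
A_\ch=\frac{-2\sqrt{2\pi}}{(q_0-i)^2}\,
\frac{e^{i\pi(N+\operatorname{sgn}H)/4}}{|r_1\cdots r_N\det H|^{1/2}}
\prod_{l=1}^{N-1}\frac{n(n-q)}{n+q}(s_l,\xi_l).
\]
Here $H$ is the Hessian, the $r_l$ are the lengths of the flights, and $q$ is taken at
$k=h^{-1}$. Since $n$ is imaginary and $q$ is real and even, $|A_\ch|$ is a positive
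constant, and $A_\ch$ does not depend on the orientation. We set
\[
\alpha_\ch=c_0h^{3/2+2a}A_\ch e^{iL/h}.
\]

Expand the kernels of $\Qf$, localized near the pairs of endpoints, in Fourier series.
The two points in each pair are different, so Theorem \ref{T4.4} $3^\circ$ applies
together with \eqref{eq:5.9}. Moreover,
\[
\frac1{2\pi i}\int_\Gamma\hat\varphi'(k-h^{-1})e^{ikt_0}\,dk
=-t_0\varphi(t_0)e^{it_0/h}+O(h^\infty).
\]
In case $2^\circ$, the two orientations in the term $p=1$ give the stated expression.
The terms $p\ge2$ are $o(h^{3/2+2a})$ by \eqref{eq:5.8}. In case $3^\circ$, the term
$p=1$ is $O(h^\infty)$. The term $p=2$ has the factor $-\frac12$, two orderings of the
chords and four choices of orientation, and gives the stated expression. The terms
$p\ge3$ are $o(h^{3+4a})$ by \eqref{eq:5.8}.
\end{proof}

\section{Determination of generic domains}\label{sec6}

The exponent $a$ may be irrational, so we use the o-minimal counterpart of algebraic
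independence. \emph{Definable} will mean definable in the real field with
exponentiation, with $a$ as a parameter. This structure is o-minimal (Wilkie
\cite{W96}) and has analytic cell decomposition (van den Dries and Miller
\cite{DM94}). For a finite set $A$ of further parameters, the \emph{rank} $\rk(b/A)$
of a real tuple $b$ is the least dimension of a set that contains $b$ and is definable
over $A$. It is additive \cite{P88}:
\[
\rk(b,c/A)=\rk(b/A,c)+\rk(c/A).
\]
A tuple $b\in\R^n$ is \emph{independent} if it has rank $n$. Every definable set
containing it then contains a neighborhood of it. A sequence is independent if its
finite parts are.

\begin{defn}\label{D6.1}
$\Omega$ is \emph{generic} if for any $m$ different points $x_i\in\partial\Omega$, with
normals $\nu_i$ and curvatures $\kappa_i$,
\[
\rk\bigl(\ell,(x_i,\nu_i,\kappa_i)_{i\le m}\bigr)\ge3m+1.
\]
\end{defn}

The tuple lies in a space of dimension $4m+1$. The condition says that by choosing $m$
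points on the curve one can satisfy no more than $m$ relations.

For $\delta>0$, let $\mathcal X_\delta$ be the Banach space of real $2\pi$-periodic
functions with a bounded holomorphic extension to $|\Im\theta|<\delta$. The elements $p$
with $p+p''>0$ form an open subset $\mathcal X_\delta^+$, and are support functions of
analytic convex domains with positive curvature. Every such domain occurs for some
$\delta$.

\begin{lem}\label{L6.2}
The generic domains form a residual subset of $\mathcal X^+_\delta$.
\end{lem}

\begin{proof}
The data $(x,\nu,\kappa)$ correspond diffeomorphically to $(\theta,p,p',p'')$, and
$\ell=\int p\,d\theta$. There are countably many definable sets of dimension at most
$3m$, and each is a finite union of manifolds $W$ of codimension at least $m+1$.
Consider the set of $p$ for which the tuple lies in a given compact part of $W$, for
some angles $\theta_i$ with a given minimal separation. This set is closed. To see that
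it has no interior, let $u$ range over the small trigonometric polynomials of degree at
most $3m$. The map from $(\theta_1,\dots,\theta_m,u)$ to the tuple of $p+u$ is a
submersion. Indeed, the $2$-jets can be prescribed by Hermite interpolation, and
$\prod_i(1-\cos(\theta-\theta_i))^2$ changes only $\ell$. So the preimage of $W$ has
codimension greater than $m$, and its projection to the $u$-space is a null set.
\end{proof}

\begin{lem}\label{L6.3}
Let $\Omega$ be generic. The number $\ell$ and the lengths of the different primitive
periodic trajectories are linearly independent over $\mathbb Q$. All normal chords are
nondegenerate, and the coordinates of all their endpoints are independent. There are
infinitely many normal chords.
\end{lem}

\begin{proof}
A normal chord, run forth and back, is a primitive periodic trajectory. Let
$x_1,\dots,x_m$ be the different vertices of finitely many periodic trajectories. By the
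law of reflection, each $\nu_i$ is a definable function of the vertices. Therefore
$(\ell,(x_i,\kappa_i)_{i\le m})\in\R^{3m+1}$ is independent.

Different primitive trajectories share no edge, and the functions $|x_i-x_j|$, $i<j$, are
linearly independent on every open set. This excludes a rational relation between the
lengths and $\ell$. In the Hessian of a chord, the curvatures appear only on the diagonal,
where each entry is a nonconstant affine function of the curvature at that vertex. So the
determinant is a nonzero polynomial in the $\kappa_i$, and it does not vanish.

For the last assertion, let $s_j(s)\in\R$ be the lifted $j$'th vertex, and $\xi_j(s)$ the
tangential velocity there, of the trajectory starting at $(s,0)$. Let $w$ be an endpoint of
a segment realizing the minimal width $L$, and put $w_j=s_j(w)$. The numbers
$\eta_j=s_j'(w)$ satisfy
\[
\eta_{j+1}+\eta_{j-1}=2\mu_j\eta_j,\qquad \mu_j=L\kappa(w_j)-1=\mu_{j+2}.
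\]
Minimality of the width gives $L\le\kappa(w_0)^{-1}+\kappa(w_1)^{-1}$, that is,
$\mu_0\mu_1\le1$. The inequality is strict by independence. Then $(\eta_j)$ changes sign
infinitely often. Otherwise it would eventually have one strict sign, which is impossible
since $\eta_{j+2}+\eta_{j-2}=(4\mu_0\mu_1-2)\eta_j$ with a coefficient less than $2$.

For $w_0<s<w_1$ let $e_j=s_j(s)-w_j$, and let $\sigma_N(s)$ be the number of sign changes in
\[
e_0,\ e_1,\ \dots,\ e_N,\ -\xi_N .
\]
If $e_j=0$, then $\xi_j\ne0$, since the two trajectories are different. By convexity,
$e_{j-1}$ then has the sign of $\xi_j$, and $e_{j+1}$ has the opposite sign. So every zero
among $e_1,\dots,e_N$ has neighbors of opposite signs. Hence $\sigma_N$ is locally constant
where $\xi_N\ne0$, and it changes by at most $1$ across an isolated zero of $\xi_N$. Near
$w_1$ we have $\sigma_N\le1$. Near $w_0$, $\sigma_N$ is at least the number of sign changes in
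$\eta_0,\dots,\eta_N$. So the number of zeros of $\xi_N$ is unbounded as $N\to\infty$, and each
zero is an endpoint of a normal chord.
\end{proof}

In the next two lemmas, M\"obius transformations are allowed to reverse the orientation.
They preserve the function $\mathcal I$ in \eqref{eq:1.4}.

\begin{lem}\label{L6.4}
Let $(u_j)_{j\in\N}$ and $(u_j')_{j\in\N}$ be two sequences in $\R^2\times\R^2$, each of them
independent, with $\mathcal I(u_i,u_j)=\mathcal I(u_i',u_j')$ for $i\ne j$. Then there is a
M\"obius transformation that maps $u_j$ to $u_j'$, as unordered pairs, for infinitely many $j$.
\end{lem}

\begin{proof}
For fixed $u=(x,y)$, the gradients $\nabla_u\mathcal I(u,w)$ span $\R^4$ as $w$ varies. To see
this, let one point of $w$ approach $x$ or $y$ from various directions. So the Jacobian of
$u\mapsto(\mathcal I(u,w_l))_{l\le4}$ is analytic and not identically zero on the connected
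space of configurations of different points. It is therefore nonzero at independent tuples.
Thus for $j>4$, $(u_j,u_j')$ belongs to the set of $(u,u')$ for which $u'$ is a regular solution
of
\[
\mathcal I(u',u_l')=\mathcal I(u,u_l),\qquad l=1,\dots,4.
\]
This set has discrete fibers over $u$. By cell decomposition it is a finite union of graphs of
analytic maps on cells in $\R^4$, all definable over one finite set $A$.

The integers $\rk(A/u_1,\dots,u_j)$ are eventually constant. By additivity, the $u_j$ are then
independent over $A$ after finitely many have been discarded. In particular they lie in open
cells. So there is a connected open cell $C$ and an analytic map $\Phi=(\Phi_1,\Phi_2)$ on it,
with $u_j'=\Phi(u_j)$ for infinitely many $j$. By independence,
\begin{equation}\label{eq:6.1}
\mathcal I(\Phi(u),\Phi(w))=\mathcal I(u,w)
\end{equation}
on an open subset of $C\times C$.

Now $\mathcal I(u,w)$ tends to infinity exactly when a point of $u$ approaches a point of $w$.
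Such collisions form a set of codimension $2$. By analytic continuation, \eqref{eq:6.1} holds
on its complement in $C\times C$, and $\Phi(u),\Phi(w)$ have a common point exactly when $u,w$
do.

Restrict $\Phi$ to a product of two discs so small that they are disjoint and that
$\Phi_1,\Phi_2$ have disjoint ranges. Then $\Phi(x,y)$ and $\Phi(x,y')$ always have a common
component. By analyticity one component is independent of $y$, and likewise one is independent
of $x$. Neither is constant. So, after an interchange if necessary, $\Phi(x,y)=(F(x),H(y))$ with
$F,H$ injective. In \eqref{eq:6.1} put $u=(x,y)$, $w=(x+te,y')$, $|e|=1$, and let $t\to0$. This
gives
\[
|DF(x)e|\,\frac{|H(y)-H(y')|}{|H(y)-F(x)|\,|H(y')-F(x)|}
=\frac{|y-y'|}{|y-x|\,|y'-x|}.
\]
Let $\iota,\iota'$ be the inversions centered at $x$ and $F(x)$. The identity says that
$\iota'H\iota$ multiplies distances by a constant. So $H$ is the restriction of a M\"obius
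transformation $M$, with $M(x)=F(x)$. As $M$ is determined by $H$, we get $\Phi=(M,M)$ locally,
and then on $C$ by analyticity.
\end{proof}

\begin{lem}\label{L6.5}
Let $\Omega$ be generic, and let a M\"obius transformation $M$ map $\partial\Omega$ onto the
boundary of a strictly convex domain $\Omega'$. Suppose that infinitely many endpoints of normal
chords of $\Omega$ are mapped to endpoints of normal chords of $\Omega'$. Then $M$ is a
similarity.
\end{lem}

\begin{proof}
Assume that $o=M^{-1}(\infty)$ is finite; it is not on $\partial\Omega$. For each endpoint $x$ as
in the statement, let $X(x)\subset\partial\Omega$ consist of the vertices of the chord from $x$
and the preimages of the vertices of the chord from $Mx$. By the law of reflection and
conformality, the normals at these points are definable from $X(x)$ and $M$.

Let $y$ and $My'$ be the vertices following $x$ and $Mx$. Both the line through $x,y$ and the
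circle through $x,y',o$ are normal to $\partial\Omega$ at $x$. In complex notation,
\[
\Im\frac{(y'-x)(x-o)}{(y'-o)(y-x)}=0.
\]
The fraction is a nonconstant rational function of $x$. Hence $\rk(x/y,y',M)\le1$.

Choose seven such endpoints successively, each outside the sets $X(\cdot)$ of the preceding ones.
Let the union of the seven sets have $m$ points. List these set by set, with each chosen endpoint
last in its set. By additivity the positions have rank at most $2m-7$ over $M$. Since $M$ has six
real parameters, the tuple in Definition \ref{D6.1} has rank at most
$6+(2m-7)+m+1=3m$. This contradicts genericity.
\end{proof}

We can now prove the main result.

\begin{thm}\label{T6.6}
Let $0<a<1$. Let $\Omega,\Omega'\subset\R^2$ be bounded convex domains with real-analytic
boundaries of positive curvature, both generic. If they have the same eigenvalues in
\eqref{eq:1.1}, counted with multiplicity, then they are congruent.
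\end{thm}

\begin{proof}
Let $\mathcal C$ be the set of lengths of the normal chords of $\Omega$. Let $\mathcal P$ consist of
$\ell$ and the lengths of those primitive periodic trajectories that are not doubled normal chords.
Primes refer to $\Omega'$. By Lemma \ref{L6.3}, different chords have different lengths,
$\mathcal C\cup\mathcal P$ is linearly independent over $\mathbb Q$, and
\[
\mathcal L=\bigcup_{L\in\mathcal C}2\N L\ \cup\ \bigcup_{p\in\mathcal P}\N p .
\]
For different $L_1,L_2\in\mathcal C$, Theorem \ref{T5.3} therefore applies at $L_1$, $L_2$ and
$L_1+L_2$, and shows that the wave trace is singular there. The two domains have the same wave trace.
By Theorem \ref{T5.3} $1^\circ$ for $\Omega'$, the three numbers lie in
\[
\mathcal S'\cup\bigcup_{p'\in\mathcal P'}\N p'.
\]
Suppose that $L_1\in\N p'$. In the basis $\mathcal C'\cup\mathcal P'$, the number $L_1+L_2$ then has
a positive coefficient of $p'$, so it lies in $\N p'$. This contradicts the independence of $L_1$ and
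$L_2$. Hence $\mathcal C\subset\mathcal S'$, and by symmetry $\mathcal S=\mathcal S'$. The
indecomposable elements of this semigroup form the set $\mathcal C=\mathcal C'$.

We thus have a length-preserving bijection $\ch_j\leftrightarrow\ch_j'$ between the two infinite
sets of normal chords. Let $u_j,u_j'$ be their pairs of endpoints. For $i\ne j$, choose test functions
$\varphi_i,\varphi_j,\varphi_{ij}$ with small supports around $t_0=L_i$, $L_j$, $L_i+L_j$, normalized
by $2t_0\varphi(t_0)=1$. By Theorem \ref{T5.3},
\[
\mathcal I(u_i,u_j)=
\lim_{h\to0}\frac{\Theta_{\varphi_{ij}}(h)}{\Theta_{\varphi_i}(h)\,\Theta_{\varphi_j}(h)}
=\mathcal I(u_i',u_j').
\]
By Lemmas \ref{L6.3} and \ref{L6.4}, a M\"obius transformation $M$ maps $u_j$ to $u_j'$ for infinitely
many $j$. The closed analytic curves $M(\partial\Omega)$ and $\partial\Omega'$ in the sphere have
infinitely many common points, so they coincide. By Lemma \ref{L6.5}, $M$ is a similarity. A dilation
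by $c$ divides $k_1$ by $c$, so $M$ is an isometry.
\end{proof}

\begin{rem}
Analyticity of the boundaries was used only to conclude that
$M(\partial\Omega)=\partial\Omega'$. For generic smooth domains the proof shows that the lengths of
the normal chords are spectral invariants. These lengths lie outside $\mathcal L$, so the classical
Poisson relation fails for $(-\Delta)^a$, for every $0<a<1$.
\end{rem}

\section{Appendix. The glancing region}\label{secA}

The expansion in Lemma \ref{L5.2} is not available at $\xi=\pm1$. It is replaced by a weighted energy
estimate, expressing that the solution there travels along the boundary with speed close to $1$.

\begin{lem}\label{LA.1}
Let $I$ be a bounded open interval with $\ol I\subset\R_+\setminus\ell\N$. Each point $(s_0,\pm1)$ has
a neighborhood such that, for cutoffs $b,b'$ supported in it and $\varphi\in C_0^\infty(I)$,
\[
b'\int_\Gamma\hat\varphi'(k-h^{-1})\Ql G_\tau\,dk\ b=O(h^\infty),
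\]
uniformly for $0\le\tau\le1$.
\end{lem}

\begin{proof}
We treat the sign $+$. Taylor expand $\Ql$ at $k=h^{-1}$. The coefficients are local, and the $j$'th
is $O(h^j)$. So it suffices to prove the estimate with $\hat\varphi$ in place of
$\hat\varphi'\Ql$, for all $\varphi\in C_0^\infty(I)$.

Take $t_1>\sup I$, and $\phi_0\in C^\infty(\T,[0,1])$ equal to $0$ near $s_0$ and to $1$ near
$s_0-\ol I$. Put
\[
\phi(t,s)=\phi_0(s-t)-t/(2t_1),\qquad T=2t_1+2.
\]
Then $\phi\le\frac14$ near $(0,s_0)$, $\phi\ge\frac12$ near $\ol I\times\{s_0\}$, and $\phi\le0$ for
$t\ge2t_1$. Below, $\varepsilon>0$ is small, depending only on $\phi$, $\Omega$ and $a$.

For $\|g\|_{-1/2}\le1$ and $\theta\in C_0^\infty(\,]-\varepsilon,\varepsilon[\,)$, let
\[
v(k)=k^{-1}\A_\tau^{-1}\gamma_0^*bg,\qquad
V(t)=\int_\Gamma e^{-ikt}\hat\theta(k-h^{-1})v(k)\,dk .
\]
Then $V$ solves the wave equation, it is $O(h^{-C})$ for bounded $t$, and it is $O(h^\infty)$ for
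$t\le-2\varepsilon$ by Lemma \ref{L2.1}. Since $\varphi$ is a finite sum of functions
$\theta(\cdot-t)$ with $t\in I$, we have to show that $b'\gamma_0V(t)=O(h^\infty)$ for $t\in I$.

\emph{Localization.} Let $\beta$ equal $1$ near $\pm1$ and be supported within $\varepsilon$ of these
points. Apply Lemma \ref{L5.2} with a cutoff equal to $1$ near $\supp(1-\beta)$. If $\supp b$ is small
enough, the trajectories in that lemma do not meet it. Then $1-\beta(hD_s)$, applied to either of the
Cauchy data of $v$, has delay in $[T+1,\infty[$ modulo negligible terms. So for $t\le T$, up to
$O(h^\infty)$, we may replace $v$ by the layer potentials of $\beta(hD_s)$ applied to its Cauchy data.
All derivatives of these potentials are polynomially bounded in $h^{-1}$.

The potentials are $O(h^\infty)$ outside the region
\begin{equation}\label{eq:A.1}
d\le C\sqrt\varepsilon,\qquad\bigl||hD_s|-1\bigr|\le C\sqrt\varepsilon,
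\end{equation}
where $(s,d)$ are normal coordinates. To see this, let $r=|x-x(s')|$, and consider first the part of
the kernels where $r\ge h^{1/2}$. Integration by parts in $s'$ leaves only the pairs with
$|\partial_{s'}r|\ge1-2\varepsilon$. For these, $r\le C\sqrt\varepsilon$ since $\kappa>0$, and
$|\partial_sr|=1+O(\sqrt\varepsilon)$. Integration by parts in $s$ then gives \eqref{eq:A.1}. For the
part where $r\le2h^{1/2}$, each application of $\partial_s+\partial_{s'}$ to the kernels costs at most
$h^{-1/2}$, so Lemma \ref{L2.1} $1^\circ$ applies.

Let $\eta(d)$ cut off to the collar. Let $B\in C_0^\infty(\R_+)$ equal $1$ on $[\frac12,2]$, and let
$\zeta\in C_0^\infty(\,]-2,T[\,)$ equal $1$ on $[-1,T-1]$. For an arbitrary $M>0$ put
\[
\lambda=M\log(1/h),\qquad W=e^{\lambda\phi}\zeta(t)B(hD_s)\eta(d)V .
\]
By \eqref{eq:A.1}, the commutators with $B$ and $\eta$ give errors $O(h^\infty)$. Moreover, with
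$L_2$-norms over $\R\times\Omega$,
\begin{equation}\label{eq:A.2}
\|(ih\partial_t-1)W\|+\|(hD_s-1)W\|+\|dW\|\le C\sqrt\varepsilon\,\|W\|+O(h^\infty).
\end{equation}

\emph{The estimate.} By Lemma \ref{L4.2}, the operator $zQ_\tau$, with $z=ih\partial_t$, agrees
microlocally near $z=\xi=1$ with a nonnegative selfadjoint $\psi$do $\mathsf Q$ on $\R\times\T$ with
compactly supported symbol in $(z,\xi)$. We obtain
\[
e^{\lambda\phi}(\partial_t^2-\Delta)e^{-\lambda\phi}W=F,\qquad
h\partial_\nu W=e^{\lambda\phi}\mathsf Qe^{-\lambda\phi}\gamma_0W+F_0 .
\]
Up to $O(h^\infty)$, the terms $F,F_0$ come from the source near $(0,s_0)$ and from $\zeta'$ near
$[T-1,T]$. So they are $O(h^{-C-M/4})$, with $C$ independent of $M$. By the calculus with logarithmic
weights (\cite{Zw12}, Ch.\ 8),
\[
\|e^{\lambda\phi}\mathsf Qe^{-\lambda\phi}-\mathsf Q\|\le(C+o(1))h\lambda,
\]
with $C$ independent of $M$ and $\varepsilon$.

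Multiply the equation by $\ol W$ and use Green's formula. We write $\mathcal E$ for terms that are
$O(h^{-C-M/2})$. The real part, with \eqref{eq:A.2} and $\mathsf Q\ge0$, gives
\[
\|h\partial_dW\|^2\le C\sqrt\varepsilon\,\|W\|^2+o(h)\|\gamma_0W\|^2+\mathcal E .
\]
Since $h\|\gamma_0W\|^2\le C\|W\|\,\|h\partial_dW\|$, it follows that
\[
h\|\gamma_0W\|^2\le C\varepsilon^{1/4}\|W\|^2+\mathcal E.
\]
The imaginary part, multiplied by $h/\lambda$, gives
\[
\Bigl|2\Im\int(\partial_t\phi\,h\partial_tW-\nabla\phi\cdot h\nabla W)\ol W\,dx\,dt\Bigr|
\le Ch\|\gamma_0W\|^2+\varepsilon\|W\|^2+\mathcal E .
\]
By \eqref{eq:A.2} and $(\partial_t+\partial_s)\phi=-1/(2t_1)$, the left-hand side is at least
$(t_1^{-1}-C\sqrt\varepsilon)\|W\|^2-O(h^\infty)$. For small $\varepsilon$ we conclude that $W$ and
$\gamma_0W$ are $O(h^{-C-M/4})$.

Near $\ol I\times\{s_0\}$ the weight is at least $h^{-M/2}$. So $B(hD_s)\gamma_0V$ is
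$O(h^{M/4-C})$ in $L_2$ there. As $M$ is arbitrary and the derivatives are polynomially bounded, it is
$O(h^\infty)$ there in every norm.
\end{proof}

\end{document}
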